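\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\ot}{\otimes}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\hol}{hol}
\newcommand{\Gr}{\mathrm{Gr}}

\title{Isospectral deformations of connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

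\begin{document}

\begin{abstract}
We construct, on every closed Riemannian manifold of dimension at least three, continuous families of irreducible connections that are pairwise gauge inequivalent and whose Laplacians all have the same spectrum. Such families exist on every vector bundle of large enough rank, and their dimension grows quadratically with the rank. Thus the Guillemin-Kazhdan rigidity theorem has no analogue for connections, even in negative curvature with simple length spectrum, and two conjectures of Ceki\'c and Lefeuvre fail even locally. Along the families, the contracted Bismut-Chern-Simons form of a path of connections vanishes on closed geodesics, and this vanishing is realized at the level of operators. Finally, we show that loop differential K-theory separates their members.
\end{abstract}

\maketitle
\allowdisplaybreaks
\setcounter{tocdepth}{2}
\tableofcontents

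\section{Introduction}

A basic question in spectral geometry is whether a geometric structure can be deformed without changing its spectrum. For Riemannian metrics this can happen, as Gordon and Wilson showed \cite{GW}, but it cannot happen in negative curvature, by the theorems of Guillemin-Kazhdan \cite{GK} and Croke-Sharafutdinov \cite{CrS}. The reason is that the spectrum records information along closed geodesics, and in negative curvature there are enough closed geodesics to detect every non-trivial deformation. If the length spectrum is simple, which is a generic condition \cite{Ab,An}, the same method shows that the spectrum of a Schr\"odinger operator determines its scalar potential.

The corresponding question for gauge fields concerns a metric connection $\nabla$ on a vector bundle over a fixed closed manifold $M$, and the spectrum of its Laplacian $\nabla^*\nabla$. Here the data along a closed geodesic is the trace of holonomy. The strongest results are due to Ceki\'c and Lefeuvre. In \cite{CL1} they show that, on an Anosov manifold of dimension $n\geq3$, these traces determine a connection up to gauge in a neighborhood of any \emph{generic} connection. So does the spectrum, if the length spectrum is simple. In \cite{CL2} they prove global uniqueness in negative curvature for bundles of small rank, of the order of $n$ at most. For the magnetic case see also \cite{DF}. They make two conjectures.
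\begin{enumerate}
\item[(I)] The genericity assumption is unnecessary, and on an Anosov manifold of odd dimension $n\geq 3$ the traces of holonomy along primitive closed geodesics determine the connection \cite[\S1.2]{CL1}.
\item[(II)] On a negatively curved manifold of odd dimension with simple length spectrum, the spectrum of $\nabla^*\nabla$ determines the connection \cite[Conjecture 1.3]{CL2}.
\end{enumerate}
The weakest form of these statements is the analogue of the Guillemin-Kazhdan theorem: on such a manifold, an isospectral path of connections stays in one gauge equivalence class.

The isospectral connections that we know of in the literature require special metrics, having a symmetry on the manifold or on a cover; see Kuwabara \cite{Ku} and \cite{GKSW}, and compare \cite{GS}. For holonomy alone, there are counterexamples in even dimensions \cite{CL2}, and Paternain has constructed families of connections on surfaces with trivial holonomy along all closed geodesics \cite{P1,P2}.

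In this paper we show that even the weakest form fails, and that it fails for every metric. Let $\F$ be $\R$ or $\C$, and let $\Gr_k$ be the Grassmannian of $\lfloor k/2\rfloor$-planes in $\F^k$, which has dimension $\lfloor k^2/4\rfloor$ over $\F$.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected Riemannian manifold of dimension $n\geq3$, let $k\geq2$, and let $E\to M$ be a Euclidean or Hermitian vector bundle of rank at least $\frac k2(n^2+n+2)+n$. Then there is a smooth family of metric connections $\nabla^U$ on $E$, $U\in\Gr_k$, with the following properties.
\begin{enumerate}
\item The Laplacians $(\nabla^U)^*\nabla^U$ have the same spectrum, with multiplicities. This remains true after tensoring with any flat metric bundle, and on any finite cover of $M$.
\item Along each closed geodesic, the eigenvalues of the holonomy of $\nabla^U$ do not depend on $U$.
\item Each $\nabla^U$ is irreducible, and no two of them are gauge equivalent.
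\end{enumerate}
\end{thm}

No assumption is made on the curvature, the length spectrum or the topology of $M$. Taking $k=2$ we obtain the following.

\begin{cor}\label{cor:main}
On every closed connected Riemannian manifold of dimension $n\geq3$, every real or complex vector bundle of rank at least $n^2+2n+2$ carries a non-trivial isospectral deformation of irreducible connections. Neither the spectrum nor the traces of holonomy along closed geodesics are locally injective on its moduli space of connections. In particular, conjectures {\rm(I)} and {\rm(II)} are false on every manifold to which they apply.
\end{cor}

The holonomy of our families can be described using a form of Tradler, Wilson and Zeinalian \cite{TWZ}. They attach to a path of connections $\nabla_s$ an odd form $BCS(\nabla_s)$ on the free loop space $LM$, whose degree one part satisfies
\[
\iota\, BCS_1(\nabla_s)=\Tr\hol(\nabla_1)-\Tr\hol(\nabla_0),
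\]
where $\iota$ is contraction with the generator of the circle action. They observe that this form is exact when the velocity $\nabla_s'$ of the path is an infinitesimal gauge transformation. We allow the gauge parameter to depend on a unit tangent vector $v$. The function $\iota\, BCS_1$ then still vanishes on closed geodesics, but it need not vanish on other loops. Gauge transformations over the unit tangent bundle are a familiar tool in inverse problems \cite{P1,GPSU,CL1}.

The parameter we use is built from the projection of a $1$-form onto the direction $v$. This projection is the symbol of the Hodge projection onto exact forms, which commutes with the Hodge Laplacian on any manifold, a fact exploited in \cite{JS}. The main point of the paper is that the same parameter, with the Hodge projection in place of its symbol, can be made to conjugate the connection Laplacians exactly. The obstruction is the Ricci term in the Weitzenb\"ock formula. We cancel it by coupling $1$-forms to $2$-forms through a square root of the shifted curvature operator of $M$; see Proposition \ref{prop:exist} and Theorem \ref{thm:iso}.

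In Theorem \ref{thm:hom} we show that the resulting connections are irreducible and pairwise inequivalent. Section \ref{sec:implications} compares the various equivalence relations in a diagram. In the last section we show that our connections are linearly independent in the loop differential K-theory of \cite{TWZ}, although in dimensions three and four they all define the same class in differential K-theory.

Two questions are left open. Our construction does not cover surfaces, and we do not know the smallest rank in which an isospectral deformation exists for all metrics. Our smallest examples have rank $n^2+n+3$.

\section{The Bismut-Chern-Simons Form on Closed Geodesics}\label{sec:BCS}

In this section we recall what we need from \cite{TWZ}, and restrict it to closed geodesics. Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\geq 3$. A \emph{metric bundle} is a Euclidean or Hermitian vector bundle, and all connections preserve the metric. For a real bundle, forms on $LM$ are those of its complexification.

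Let $\gamma:\R/\Z\to M$ be a smooth loop. We write $\hol(\gamma,t)\in\End(E_{\gamma(t)})$ for the inverse of parallel transport once around $\gamma$, starting at $\gamma(t)$. This is a parallel section of $\End(E)$ along $\gamma$, so its trace $\Tr\hol(\nabla)(\gamma)$ does not depend on $t$.

\begin{defn}
Let $\nabla_s$, $s\in[0,1]$, be a path of connections on $E$, with velocity $\nabla_s'\in\Omega^1(M;\End E)$ and holonomy $\hol_s$. The degree one part of the Bismut-Chern-Simons form takes on a vector field $Y$ along $\gamma$ the value
\[
BCS_1(\nabla_s)_\gamma(Y)=\int_0^1\!\!\int_0^1\Tr\big(\nabla_s'(Y(t))\,\hol_s(\gamma,t)\big)\,dt\,ds .
\]
\end{defn}

The full form $BCS(\nabla_s)$ is defined in \cite[Definition 4.1]{TWZ}. It restricts on constant loops to the Chern-Simons form $CS(\nabla_s)=\int_0^1\Tr(\nabla_s'e^{R_s})\,ds$, where $R_s$ is the curvature. By \cite[Theorem 4.3]{TWZ},
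\[
(d+\iota)BCS(\nabla_s)=BCh(\nabla_1)-BCh(\nabla_0),
\]
where $BCh$ is Bismut's extension \cite{B} of the trace of holonomy to an even form on $LM$. We will use the degree zero part of this identity,
\begin{equation}\label{eq:homotopy}
\big(\iota\, BCS_1(\nabla_s)\big)(\gamma)=BCS_1(\nabla_s)_\gamma(\dot\gamma)=\Tr\hol(\nabla_1)(\gamma)-\Tr\hol(\nabla_0)(\gamma).
\end{equation}

Let $\pi:SM\to M$ be the unit tangent bundle. We denote by $X_s$ the covariant derivative along the geodesic flow, induced by $\nabla_s$, on sections of $\pi^*\End(E)$.

\begin{defn}
A path $\nabla_s$ is a \emph{geodesic gauge path} if there is a smooth family of sections $\xi_s$ of $\pi^*\End(E)$ such that
\[
\nabla_s'(v)=(X_s\xi_s)(v)\qquad\text{for all }v\in SM\text{ and all }s.
\]
\end{defn}

If $\xi_s$ is pulled back from $M$, this says that $\nabla_s$ moves by gauge transformations, which is the case treated in \cite[Section 6]{TWZ}.

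\begin{prop}\label{prop:geodesic}
If $\nabla_s$ is a geodesic gauge path, then $\iota\, BCS_1(\nabla_s)$ vanishes at every closed geodesic. The holonomies of $\nabla_0$ and $\nabla_1$ along a closed geodesic have the same eigenvalues.
\end{prop}

\begin{proof}
Let $\gamma$ be a closed geodesic of length $\ell>0$. The covariant derivative of $t\mapsto\xi_s(\dot\gamma(t)/\ell)$ along $\gamma$ is $\nabla_s'(\dot\gamma)$. Since $\hol_s(\gamma,t)$ is parallel,
\[
\Tr\big(\nabla_s'(\dot\gamma(t))\hol_s(\gamma,t)\big)=\frac{d}{dt}\Tr\big(\xi_s(\dot\gamma(t)/\ell)\hol_s(\gamma,t)\big),
\]
and this integrates to zero over $\R/\Z$. By \eqref{eq:homotopy}, applied to $\gamma$ and its iterates, all powers of the two holonomies have the same trace. Hence they have the same eigenvalues.
\end{proof}

\begin{rmk}
The Feynman-Kac formula expresses the heat trace of $\nabla^*\nabla$ as an integral of the trace of holonomy over Brownian loops, compare \cite{B}. So, informally, a path is isospectral when $\iota\, BCS_1$ has mean zero on the loop space for every time parameter, and gauge trivial when $\iota\, BCS_1$ vanishes identically. We use this picture only as a guide.
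\end{rmk}

\section{The Connections $\nabla^U$}\label{sec:construction}

We first write down a large supply of geodesic gauge paths, and then single out those that will turn out to be isospectral.

We identify $TM$ with $T^*M$ and write $\Lambda^p=\Lambda^pT^*M$. Let $\e_v$ denote exterior multiplication by $v$, so that $\e_v^*$ is contraction with $v$. For a local orthonormal frame $e_1,\dots,e_n$ we put $\e_a=\e_{e_a}$. The forms $e_a\wedge e_b$, $a<b$, are orthonormal. Let $W=\F^k$, and let
\[
E_0=\Lambda^0\ot W,\qquad E_1=\Lambda^1\ot W.
\]
The bundles $\Lambda^p\ot W$ always carry the Levi-Civita connection. Operators on forms and operators on $W$ act on the respective factors, and so they commute with each other.

\begin{defn}\label{defn:coupling}
A \emph{coupling} consists of a metric bundle $G$ with a connection, a parallel isometric embedding $j:E_0\to G$, and a bundle map $L:\Lambda^2\ot W\to G$. We write $\nabla$ for the direct sum connection on $E=G\oplus E_1$. For each isometry $U$ of $W$ we put
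\[
B^U(v)=jU\e_v^*+L\e_v:\ E_1\to G,
\]
extended by zero on $G$, and we define a connection on $E$ by
\[
\nabla^U=\nabla+A^U,\qquad A^U(v)=B^U(v)-B^U(v)^*.
\]
\end{defn}

\begin{prop}\label{prop:path}
For any coupling and any smooth path $U_s$ of isometries of $W$, the path $\nabla^{U_s}$ is a geodesic gauge path. One may take
\begin{equation}\label{eq:xi}
\xi_s(v)=U_s^{-1}U_s'\;\e_v\e_v^*\ \text{ on }E_1,\qquad \xi_s(v)=0\ \text{ on }G.
\end{equation}
\end{prop}

\begin{proof}
We drop the index $s$. The section $\xi$ is skew-adjoint, and it is parallel along geodesics for the direct sum connection $\nabla$. Therefore
\[
X\xi=[A^U(v),\xi]=B^U(v)\xi-\big(B^U(v)\xi\big)^*.
\]
For a unit vector $v$ we have $\e_v^*\e_v\e_v^*=\e_v^*$ and $\e_v\e_v=0$. Hence $B^U(v)\xi=jU'\e_v^*$, which is the derivative of $B^U(v)$ with respect to $s$.
\end{proof}

Let $\mathcal R$ be the curvature operator of $M$ on $\Lambda^2$, with the sign for which $\la\mathcal R(e_a\wedge e_b),e_a\wedge e_b\ra$ is the sectional curvature. On $1$-forms we have
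\begin{equation}\label{eq:ricci}
\sum_a\e_a^*\,\mathcal R\,\e_a=\Ric,\qquad \sum_a\e_a^*\e_a=n-1,\qquad\sum_a\e_a\e_a^*=1.
\end{equation}
For a real $2$-form $\omega$ we write $\omega^*:\Lambda^2\ot W\to E_0$ for the inner product with $\omega$ in the first factor.

\begin{defn}\label{defn:admissible}
A coupling is \emph{admissible} if
\begin{enumerate}
\item[(a)] $\sum_a(\nabla_{e_a}L)\,\e_a=0$ on $E_1$,
\item[(b)] $L^*L=\mathcal R+c$ for a constant $c$, and
\item[(c)] $j^*L=\omega^*$ for a real $2$-form $\omega$.
\end{enumerate}
\end{defn}

Condition (a) looks like a differential equation for $L$. We will regard it instead as a linear equation for the connection on $G$. The following lemma shows that it can be solved.

\begin{lem}\label{lem:mu}
For $n\geq3$ the bundle map
\[
\mu:\Lambda^1\ot\mathfrak{so}(\Lambda^2)\to\Hom(\Lambda^1,\Lambda^2),\qquad\mu(\beta)=\sum_a\beta(e_a)\,\e_a,
\]
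is surjective.
\end{lem}

\begin{proof}
Suppose that $\theta$ is orthogonal to the image, and put $\theta_b=\theta(e_b)$. Then for each $a$ the tensor
\[
\sum_{b\neq a}(e_a\wedge e_b)\ot\theta_b\in\Lambda^2\ot\Lambda^2
\]
is orthogonal to all skew tensors, so it is symmetric. Its first factors lie in $e_a\wedge\Lambda^1$, and therefore so do its second factors. Thus, for $b,l\neq a$,
\[
\theta_b\in e_a\wedge\Lambda^1,\qquad\la\theta_b,e_a\wedge e_l\ra=\la\theta_l,e_a\wedge e_b\ra .
\]
If $n\geq4$, then the $2$-form $\theta_b$ is divisible by three independent $1$-forms, so it vanishes. If $n=3$, then the only possible components are $\la\theta_b,e_a\wedge e_l\ra$ with $a,b,l$ distinct. They are symmetric in $(b,l)$ and skew in $(a,l)$, so they vanish as well.
\end{proof}

We now fix the data used in the rest of the paper. Choose a real $2$-form $\omega$, not identically zero, with $d^*\omega=0$; for instance, $d^*$ of a suitable $3$-form. Choose $c$ so large that
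\[
S=\mathcal R+c-\omega\,\omega^*\in\End(\Lambda^2)
\]
is positive definite everywhere, and let $S^{1/2}$ be its positive square root. Let $F$ be any metric bundle of positive rank, and put
\begin{equation}\label{eq:data}
E_2=(\Lambda^2\ot W)\oplus F,\qquad G=E_0\oplus E_2,\qquad L=(\omega^*,L_2).
\end{equation}
Here $L_2$ is $S^{1/2}$ followed by the inclusion of $\Lambda^2\ot W$ in $E_2$, and $j$ is the inclusion of $E_0$. A connection $D$ on $E_2$, together with the trivial connection on $E_0$, makes this a coupling. Let $\mathcal A$ be the set of those $D$ for which
\begin{equation}\label{eq:divL}
\sum_a(\nabla_{e_a}L_2)\,\e_a=0 .
\end{equation}

\begin{prop}\label{prop:exist}
The set $\mathcal A$ is a non-empty affine space, and each $D\in\mathcal A$ defines an admissible coupling.
\end{prop}

\begin{proof}
Conditions (b) and (c) hold by construction. The $E_0$-component of the expression in (a) is $-(d^*\omega)^*=0$, and its $E_2$-component is \eqref{eq:divL}, which is an affine condition on $D$.

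To solve it, let $D$ be the sum of any connection on $F$ and the connection on $\Lambda^2\ot W$ obtained by adding $S^{-1/2}\beta S^{-1/2}$ to the Levi-Civita connection, where $\beta\in\Omega^1(M;\mathfrak{so}(\Lambda^2))$. This is a metric connection, and \eqref{eq:divL} becomes
\[
\mu(\beta)=-S^{1/2}\sum_a\big(\nabla^{LC}_{e_a}S^{1/2}\big)\e_a .
\]
By Lemma \ref{lem:mu} this has a smooth solution.
\end{proof}

\section{The Laplacian of $\nabla^U$}\label{sec:laplacian}

Let $\Delta_U=(\nabla^U)^*\nabla^U$. We compute this operator in terms of $d$ and $d^*$, acting on $W$-valued forms. Let $\hat\omega$ be the real skew endomorphism of $\Lambda^1$ given by $\hat\omega=\sum_a\e_a\,\omega^*\e_a$, whose matrix is $\omega_{ab}=\omega(e_a,e_b)$.

\begin{prop}\label{prop:laplacian}
For an admissible coupling and any isometry $U$ of $W$ we have, with respect to $E=G\oplus E_1$,
\[
\Delta_U=\begin{pmatrix}P&C_U\\ C_U^*&Q+\hat\omega\,(U^*-U)\end{pmatrix},
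\]
where
\begin{align*}
P&=\nabla^*\nabla+n\,jj^*+2LL^*,\\
Q&=dd^*+d^*d+1+(n-1)c,\\
C_U&=2\,jU\,d^*-2\,L\,d .
\end{align*}
\end{prop}

\begin{proof}
Write $A_a=A^U(e_a)$ and $B_a=B^U(e_a)$, and work at the center of a synchronous frame. Then
\[
\Delta_U=-\sum_a(\nabla_{e_a}+A_a)^2=\nabla^*\nabla-\sum_a\big(2A_a\nabla_{e_a}+\nabla_{e_a}A_a\big)+\sum_a\big(B_aB_a^*+B_a^*B_a\big).
\]
The middle sum is off-diagonal and the other terms are block diagonal. We treat the blocks in turn.
\begin{enumerate}
\item The tensor $v\mapsto jU\e_v^*$ is parallel, so $\sum_a\nabla_{e_a}B_a=0$ by (a). Since $d=\sum_a\e_a\nabla_{e_a}$ and $d^*=-\sum_a\e_a^*\nabla_{e_a}$, the block from $E_1$ to $G$ is $-2\sum_aB_a\nabla_{e_a}=C_U$. The block from $G$ to $E_1$ is its formal adjoint.
\item We have $B_a^*=\e_aU^*j^*+\e_a^*L^*$. In $B_aB_a^*$ the cross terms contain $\e_a\e_a$ or $\e_a^*\e_a^*$, and so they vanish. Also $\e_a^*\e_a=1$ on functions, and $\sum_a\e_a\e_a^*=2$ on $2$-forms. Hence $\sum_aB_aB_a^*=n\,jj^*+2LL^*$, which gives $P$.
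\item On $E_1$, conditions (b) and (c) and the identities \eqref{eq:ricci} give
\begin{align*}
\sum_aB_a^*B_a&=\sum_a\e_a\e_a^*+\sum_a\e_a^*L^*L\,\e_a+\hat\omega\,U^*+(\hat\omega\,U^*)^*\\
&=1+\Ric+(n-1)c+\hat\omega\,(U^*-U).
\end{align*}
The Weitzenb\"ock formula $\nabla^*\nabla+\Ric=dd^*+d^*d$ gives the last block.\qedhere
\end{enumerate}
\end{proof}

The term $\hat\omega\,(U^*-U)$ vanishes when $U$ is self-adjoint, that is, when $U$ is the reflection in a subspace of $W$. From now on we identify a point of $\Gr_k$ with the corresponding reflection.

Let $\Pi$ be the $L^2$-orthogonal projection of $W$-valued $1$-forms onto the exact ones. By the Hodge theorem it preserves smooth forms and commutes with $Q$, and
\begin{equation}\label{eq:Pi}
d\,\Pi=0,\qquad d^*\,\Pi=d^* .
\end{equation}
It also commutes with $\End(W)$.

\begin{thm}\label{thm:iso}
Fix an admissible coupling, and let $U,V\in\Gr_k$. The operator $\Phi$ on $L^2(M;E)$ given by
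\[
\Phi=1\ \text{ on }G,\qquad\Phi=(1-\Pi)+V^{-1}U\,\Pi\ \text{ on }E_1,
\]
is an isometry and satisfies $\Delta_V\Phi=\Phi\Delta_U$. In particular $\Delta_U$ and $\Delta_V$ have the same spectrum, with multiplicities. The same holds after tensoring with a flat metric bundle, and on any finite cover of $M$.
\end{thm}

\begin{proof}
Let $\Phi_1$ be the restriction of $\Phi$ to $1$-forms. It is a bijective isometry, because $V^{-1}U$ is an isometry commuting with the orthogonal projection $\Pi$. Both $\Phi_1$ and its inverse preserve smooth forms and commute with $Q$. By \eqref{eq:Pi} we have $d\,\Phi_1=d$ and $d^*\Phi_1=V^{-1}Ud^*$, and therefore
\[
C_V\Phi_1=2\,jV\,V^{-1}U\,d^*-2\,L\,d=C_U .
\]
Taking adjoints gives $C_V^*=\Phi_1C_U^*$. By Proposition \ref{prop:laplacian},
\[
\Delta_V\Phi=\begin{pmatrix}P&C_V\Phi_1\\ C_V^*&Q\Phi_1\end{pmatrix}=\begin{pmatrix}P&C_U\\ \Phi_1C_U^*&\Phi_1Q\end{pmatrix}=\Phi\Delta_U .
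\]
So $\Phi$ maps each eigenspace of $\Delta_U$ onto the eigenspace of $\Delta_V$ with the same eigenvalue.

Admissibility is a local condition, so it passes to finite covers. Proposition \ref{prop:laplacian} is local as well. It therefore holds after tensoring with a flat metric bundle, with $d$ the twisted differential, and the Hodge theorem applies to this differential too.
\end{proof}

\begin{rmk}
Along a path $U_s$ in $\Gr_k$, the theorem gives an equation of Lax type \cite{La},
\[
\tfrac{d}{ds}\Delta_{U_s}=[\Delta_{U_s},\Xi_s],\qquad\Xi_s=U_s^{-1}U_s'\;\Pi .
\]
The principal symbol of $\Pi$ at a unit covector $v$ is $\e_v\e_v^*$. So $\Xi_s$ has as its symbol the gauge parameter \eqref{eq:xi}, which is the primitive used to integrate $\iota\, BCS_1$ along closed geodesics.
\end{rmk}

\section{Further Properties of the Connections $\nabla^U$}\label{sec:further}

We now show that the deformation is not trivial. We use the coupling \eqref{eq:data}, so that $E=E_0\oplus E_1\oplus E_2$. Note that Theorem \ref{thm:iso} holds for every $D\in\mathcal A$, so we are still free to choose $D$.

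Let $\mathcal C\subset\End(E)$ be the subbundle of endomorphisms that preserve $E_0\oplus E_1$ and act on $E_2$ as a scalar. A \emph{morphism} from $\nabla^U$ to $\nabla^V$ is an $\F$-linear bundle map $\phi:E\to E$ with $\nabla^V\circ\phi=\phi\circ\nabla^U$. The following is proved in Appendix \ref{app:A}.

\begin{prop}\label{prop:generic}
There is a residual set of $D\in\mathcal A$ such that, for all $U,V\in\Gr_k$, every morphism from $\nabla^U$ to $\nabla^V$ is a section of $\mathcal C$.
\end{prop}

\begin{thm}\label{thm:hom}
Let $D$ be as in Proposition \ref{prop:generic}, and let $U,V\in\Gr_k$. A morphism from $\nabla^U$ to $\nabla^V$ is zero if $U\neq V$, and is a constant scalar if $U=V$.
\end{thm}

\begin{proof}
Let $\phi$ be a morphism. It preserves $E_0\oplus E_1$ and acts on $E_2$ by a smooth function $\lambda$.

For a section $\sigma$ of $E_2$ we have
\[
\nabla^U_v\sigma=\nabla^V_v\sigma=D_v\sigma-\e_v^*L_2^*\sigma .
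\]
Comparing components in $\nabla^V_v(\lambda\sigma)=\phi\nabla^U_v\sigma$ gives
\[
d\lambda=0,\qquad\phi\,\e_v^*L_2^*\sigma=\lambda\,\e_v^*L_2^*\sigma .
\]
Since $L_2^*$ is onto $\Lambda^2\ot W$, the vectors $\e_v^*L_2^*\sigma$ span $E_1$. So $\lambda$ is constant and $\phi=\lambda$ on $E_1\oplus E_2$.

For a section $\alpha$ of $E_1$ we have $\nabla^U_v\alpha=\nabla_v\alpha+B^U(v)\alpha$. The morphism equation now reduces to
\begin{equation}\label{eq:E0}
\phi\big(U\alpha(v)+\omega^*(v\wedge\alpha)\big)=\lambda\big(V\alpha(v)+\omega^*(v\wedge\alpha)\big).
\end{equation}
Choose a point $x$ and orthonormal vectors $v,u\in T_xM$ with $\omega(v,u)\neq0$. Taking $\alpha=u\ot w$ in \eqref{eq:E0} gives $\phi w=\lambda w$ for all $w\in W$. Thus $\phi(x)=\lambda$ on all of $E_x$. Taking $\alpha=v\ot w$ then gives $\lambda(U-V)=0$.

A morphism that vanishes at one point vanishes identically, as $M$ is connected. If $U\neq V$, then $\lambda=0$ and so $\phi=0$. If $U=V$, then $\phi-\lambda$ is a morphism vanishing at $x$, and so $\phi=\lambda$.
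\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bundle $H=(\Lambda^0\oplus\Lambda^1\oplus\Lambda^2)\ot W$ has rank $\frac k2(n^2+n+2)$, and the rank of $E$ exceeds this by at least $n$. The isometric embeddings of a fiber of $H$ into a fiber of $E$ therefore form an $(n-1)$-connected Stiefel manifold. By obstruction theory $E\cong H\oplus F$ as metric bundles, with $F$ of positive rank.

We use this $F$ in \eqref{eq:data}, and choose $D$ as in Proposition \ref{prop:generic}. Part (1) is Theorem \ref{thm:iso}. Part (2) follows from Propositions \ref{prop:geodesic} and \ref{prop:path}, since $\Gr_k$ is connected. Part (3) follows from Theorem \ref{thm:hom}, since a gauge equivalence is a non-zero morphism, and so is the orthogonal projection onto a non-zero parallel subbundle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Take $k=2$. Then $\Gr_k=\F P^1$, and $U\mapsto\nabla^U$ is continuous in the $C^\infty$ topology. So every $C^N$-neighborhood of $\nabla^U$ contains inequivalent connections with the same spectrum and the same traces of holonomy along closed geodesics.
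\end{proof}

\begin{rmk}
Taking $k=2$ and $F$ a trivial line bundle gives examples of rank $n^2+n+3$. On an orientable three-manifold, this is the trivial bundle of rank $15$. Note also that the pullback of $\nabla^U$ by a given isometry of $M$, or its complex conjugate, is equivalent to at most one member of the family. So if $M$ has a finite isometry group, as it does in negative curvature, then the deformation remains non-trivial modulo these operations.
\end{rmk}

\section{Gauge Equivalence, Isospectrality, Geodesic Holonomy}\label{sec:implications}

In this section we compare the conditions that have appeared so far. Each entry of the following diagram is a condition on a pair of connections $\nabla_0,\nabla_1$ on a Euclidean bundle, joined by a path $\nabla_s$. By \eqref{eq:homotopy}, the entries on the right do not depend on the path.
\[
\xymatrix@C=3.5em{
\textrm{Gauge equivalent}\ar@{<=>}[r]^-{(1)}\ar@{=>}[d]_{(2)} & \iota\, BCS_1=0\textrm{ on }LM\ar@{=>}[d]^{(3)}\\
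\textrm{Isospectral}\ar@{=>}[r]^-{(4)} & \iota\, BCS_1=0\textrm{ on closed geodesics}
}
\]
The equivalence (1) is classical. An orthogonal representation of a group is determined by its character, and a connection is determined up to gauge by its holonomy representation. Implications (2) and (3) are immediate. For (4) we assume that $M$ is Anosov with simple length spectrum. It is then a consequence of the trace formula of \cite{DG}; see \cite[\S1.3]{CL1}.

\subsection{Counterexamples to converses}

Theorem \ref{thm:main} shows that the converses of (2) and (3) fail, along whole paths of connections. We now show that the converse of (4) fails too. Thus a geodesic gauge path is not automatically isospectral, and Proposition \ref{prop:path} alone would not have been enough.

Take $W=\C$, $G=E_0$ and $L=\omega^*$, for any non-zero real $2$-form $\omega$, and let $U=z$ range over the unit circle. By Propositions \ref{prop:geodesic} and \ref{prop:path}, the traces of holonomy of $\nabla^z$ along closed geodesics do not depend on $z$.

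Let $R^z$ be the curvature of $\nabla^z$. Its off-diagonal blocks do not depend on $z$, because $v\mapsto z\e_v^*$ is parallel. Put $\omega_a=\e_a^*\omega$. As a row vector, $B^z(e_a)=z\,e_a^T+\omega_a^T$. Hence the diagonal blocks of $R^z(e_a,e_b)$ are
\[
2(z-\bar z)\,\omega_{ab}\ \text{ on }E_0,\qquad N_{ab}+zM_{ab}^T-\bar zM_{ab}\ \text{ on }E_1,
\]
where $M_{ab}=e_a\omega_b^T-e_b\omega_a^T$ and $N_{ab}$ does not depend on $z$. Since $\Tr(M_{ab}^2)=2\omega_{ab}^2$, the function
\[
I(z)=\int_M\sum_{a,b}\Tr\big(R^z(e_a,e_b)^2\big)
\]
is a Laurent polynomial in $z$ in which $z^2$ has the coefficient $6\int_M\sum_{a,b}\omega_{ab}^2>0$. So $I$ is not constant.

On the other hand, the coefficient of $t^{2-n/2}$ in the heat trace of a connection Laplacian is $\frac1{12}(4\pi)^{-n/2}I$ plus a term depending only on the metric and the rank \cite[Section 4.1]{Gi}. Therefore the connections $\nabla^z$ are not all isospectral. The same is true of the underlying real connections.

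\section{The Classes in Loop Differential K-theory}

Loop differential K-theory $L\widehat K^0(M)$ is the Grothendieck group of complex bundles with connection, where two connections are identified if their Bismut-Chern-Simons form is exact \cite[Section 7]{TWZ}. Using the Chern-Simons form instead gives the differential K-theory $\widehat K^0(M)$ of \cite{SS}, and there is a natural map $L\widehat K^0(M)\to\widehat K^0(M)$. We take $\F=\C$ and $D$ as in Proposition \ref{prop:generic}.

\begin{prop}
The classes of the connections $\nabla^U$, $U\in\Gr_k$, are linearly independent in $L\widehat K^0(M)$. If $n\leq4$, they all have the same image in $\widehat K^0(M)$.
\end{prop}

\begin{proof}
Morphisms of connections correspond to intertwiners of their holonomy representations of the group of based loops. These representations are unitary, so by Theorem \ref{thm:hom} they are irreducible and pairwise non-isomorphic. Their characters $\Tr\hol(\nabla^U)$ are therefore linearly independent. By \eqref{eq:homotopy} the trace of holonomy defines a homomorphism from $L\widehat K^0(M)$ to functions on $LM$, and the first claim follows.

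For the second claim we show that $CS(\nabla^{U_s})=0$ for every path $U_s$ in $\Gr_k$. Since $n\leq4$, it suffices to show that $\Tr(\nabla_s')$ and $\Tr(\nabla_s'\wedge R_s)$ vanish. The velocity $\nabla_s'(v)$ consists of the block $U_s'\e_v^*$ from $E_1$ to $E_0$ and minus its adjoint, so its trace is zero. The block of $A^U(v)$ from $E_0$ to $E_1$ is $-\e_vU-\e_v^*\omega$, and the first of these terms is parallel. So the blocks of $R_s$ between $E_0$ and $E_1$ act as the identity on the factor $W$. It follows that $\Tr(\nabla_s'\wedge R_s)$ is a multiple of $\Tr(U_s')$. This is zero, because $\Tr(U)$ is constant on $\Gr_k$.
\end{proof}

So in dimensions three and four our deformations are invisible to the spectrum, to the holonomy of closed geodesics, and to the Chern-Simons form, but they are detected by the extension of that form to the loop space.

\appendix

\section{}\label{app:A}

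In this appendix we prove Proposition \ref{prop:generic}. The idea is that a morphism which is not in $\mathcal C$ at a point $x$ imposes a new condition on $D$ at each order of its Taylor expansion, while the morphism itself depends on only finitely many parameters.

The space $\mathcal A$ is a closed affine subspace of the Fr\'echet space of connections on $E_2$, so it is a Baire space. By \eqref{eq:divL}, if $D\in\mathcal A$ and $\kappa$ is a $1$-form with values in the skew-adjoint endomorphisms of $E_2$, then $D+\kappa\in\mathcal A$ exactly when
\begin{equation}\label{eq:kappa}
\sum_a\kappa(e_a)L_2\,\e_a=0 .
\end{equation}
This condition is pointwise, so it is preserved when $\kappa$ is multiplied by a real function. We extend endomorphisms of $E_2$ by zero to $E$.

\begin{lem}\label{lem:kappa}
Near each $x\in M$ there are finitely many smooth solutions $\kappa_\nu$ of \eqref{eq:kappa} with the following property. If $\phi\in\End(E_x)$ commutes with $\kappa_\nu(v)$ for all $\nu$ and all $v\in T_xM$, then $\phi\in\mathcal C_x$.
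\end{lem}

\begin{proof}
For $f\in F$ and $\eta\in\Lambda^2\ot W$, let $Y_{f,\eta}$ be the skew-adjoint endomorphism
\[
Y_{f,\eta}\,\sigma=\la\sigma,\eta\ra f-\la\sigma,f\ra\eta .
\]
Let the $\kappa_\nu$ be the forms $e_l\ot Y_{f,\eta}$, with $\eta=S^{-1/2}(e_a\wedge e_b)\ot w$. Here $a,b,l$ are distinct, $w$ runs over a real basis of $W$, and $f$ runs over a local real frame of $F$. These forms satisfy \eqref{eq:kappa}, since for $\alpha\in E_1$
\[
Y_{f,\eta}L_2\,\e_l\alpha=\la e_l\wedge\alpha,(e_a\wedge e_b)\ot w\ra f=0 .
\]

Since $n\geq3$, every pair $a\neq b$ occurs. So if $\phi$ commutes with the values of the $\kappa_\nu$ at $x$, then it commutes with $Y_{f,\eta}$ for all $f$ and $\eta$ over $x$. It then preserves their common kernel, which is $E_0\oplus E_1$. For non-zero $f$ and $\eta$ it also preserves the image of $Y_{f,\eta}$, which is the span of $f$ and $\eta$. Using two independent $\eta$, we see that $\phi f=\lambda f$ for a scalar $\lambda$. From $Y_{f,\eta}f=-|f|^2\eta$ we get $\phi\eta=\lambda\eta$ for all $\eta$. In particular $\lambda$ does not depend on $f$, and $\phi=\lambda$ on $E_2$.
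\end{proof}

Fix $x\in M$, and consider the finite dimensional manifold
\[
Z=\Gr_k\times\Gr_k\times\big(\End(E_x)\setminus\mathcal C_x\big).
\]
Let $R^U_m$ be the $m$-th covariant derivative at $x$ of the curvature of $\nabla^U$, formed using $\nabla^U$ and the Levi-Civita connection. For $D\in\mathcal A$ and $z=(U,V,\phi)\in Z$ we put
\[
\mathcal E_m(D,z)=\phi\,R^U_m-R^V_m\,\phi .
\]
Let $\mathcal B_x$ be the set of $D\in\mathcal A$ for which there is a $z\in Z$ with $\mathcal E_m(D,z)=0$ for all $m\geq0$.

\begin{lem}\label{lem:meagre}
The set $\mathcal B_x$ is meagre in $\mathcal A$.
\end{lem}

\begin{proof}
Exhausting $Z$ by compact sets, we see that $\mathcal B_x$ is a countable union of closed sets. It therefore suffices to show that its complement is dense.

Fix $D\in\mathcal A$ and an integer $N\geq\dim_\R Z$. Let $y_1,y_2$ be the first two functions of a coordinate system centered at $x$. Let $\chi$ be a cutoff function equal to $1$ near $x$, supported where these functions and the $\kappa_\nu$ are defined. For real parameters $t=(t_{m,\nu,q})$, put
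\[
D_t=D+\chi\sum_{m=0}^N\ \sum_\nu\ \sum_{q=1,2}t_{m,\nu,q}\,\frac{y_q^{m+1}}{(m+1)!}\,\kappa_\nu\ \in\mathcal A .
\]
The term with coefficient $t_{m,\nu,q}$ vanishes to order $m+1$ at $x$. Modulo terms vanishing to order $m+1$, it changes the curvature of each $\nabla^U$ by
\[
t_{m,\nu,q}\,\frac{y_q^m}{m!}\,dy_q\wedge\kappa_\nu .
\]
Consequently $\mathcal E_{m'}(D_t,z)$ does not depend on $t_{m,\nu,q}$ when $m'<m$, and
\begin{equation}\label{eq:triangular}
\frac{\partial}{\partial t_{m,\nu,q}}\,\mathcal E_m(D_t,z)=(dy_q)^{\ot m}\ot\big(dy_q\wedge[\phi,\kappa_\nu]\big)\Big|_x .
\end{equation}

Now let $(t,z)$ be a solution of $\mathcal E_0=\dots=\mathcal E_N=0$. As $\phi\notin\mathcal C_x$, Lemma \ref{lem:kappa} gives a $\nu$ such that the $1$-form $[\phi,\kappa_\nu]$ is non-zero at $x$. Its wedge product with $dy_q$ is then non-zero for at least one $q\in\{1,2\}$. For this $\nu$ and $q$, the derivative \eqref{eq:triangular} is non-zero for every $m$, and we choose a real linear functional $l_m$ that does not vanish on it. The Jacobian matrix of the $N+1$ functions $l_m(\mathcal E_m)$ with respect to $t_{0,\nu,q},\dots,t_{N,\nu,q}$ is triangular and invertible.

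It follows that the solution set is locally contained in a submanifold of codimension $N+1>\dim_\R Z$. Countably many such submanifolds cover it, and each has dimension less than that of the space of parameters $t$. So the projection of the solution set to that space has measure zero. Hence there are arbitrarily small $t$ with $D_t\notin\mathcal B_x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Let $x_1,x_2,\dots$ be a dense sequence in $M$. By Lemma \ref{lem:meagre}, the connections $D$ lying in none of the sets $\mathcal B_{x_i}$ form a residual subset of $\mathcal A$. Take such a $D$, and let $\phi$ be a morphism from $\nabla^U$ to $\nabla^V$. Then $\phi$ intertwines the two curvatures and all of their covariant derivatives. Since $D\notin\mathcal B_{x_i}$, we must have $\phi(x_i)\in\mathcal C_{x_i}$ for every $i$. By continuity, $\phi$ is a section of $\mathcal C$.
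\end{proof}

\begin{thebibliography}{GKSW}

\bibitem[Ab]{Ab} R.~Abraham, \emph{Bumpy metrics}, Proc. Sympos. Pure Math. 14 (1970), 1--3.

\bibitem[An]{An} D.~V.~Anosov, \emph{On generic properties of closed geodesics}, Math. USSR-Izv. 21 (1983), 1--29.

\bibitem[B]{B} J.-M.~Bismut, \emph{Index theorem and equivariant cohomology on the loop space}, Comm. Math. Phys. 98 (1985), 213--237.

\bibitem[CL1]{CL1} M.~Ceki\'c and T.~Lefeuvre, \emph{The holonomy inverse problem}, J. Eur. Math. Soc. 27 (2025), 2187--2250; arXiv:2105.06376.

\bibitem[CL2]{CL2} M.~Ceki\'c and T.~Lefeuvre, \emph{Isospectral connections, ergodicity of frame flows, and polynomial maps between spheres}, arXiv:2209.11109.

\bibitem[CrS]{CrS} C.~Croke and V.~Sharafutdinov, \emph{Spectral rigidity of a compact negatively curved manifold}, Topology 37 (1998), 1265--1273.

\bibitem[DF]{DF} D.~dos Santos Ferreira and B.~Florentin, \emph{Magnetic spectral inverse problems on compact Anosov manifolds}, arXiv:2601.12058.

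\bibitem[DG]{DG} J.~J.~Duistermaat and V.~Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. 29 (1975), 39--79.

\bibitem[Gi]{Gi} P.~Gilkey, \emph{Invariance theory, the heat equation, and the Atiyah-Singer index theorem}, second edition, CRC Press, 1995.

\bibitem[GK]{GK} V.~Guillemin and D.~Kazhdan, \emph{Some inverse spectral results for negatively curved $2$-manifolds}, Topology 19 (1980), 301--312.

\bibitem[GKSW]{GKSW} C.~Gordon, W.~Kirwin, D.~Schueth and D.~Webb, \emph{Quantum equivalent magnetic fields that are not classically equivalent}, arXiv:1009.0404.

\bibitem[GPSU]{GPSU} C.~Guillarmou, G.~Paternain, M.~Salo and G.~Uhlmann, \emph{The X-ray transform for connections in negative curvature}, Comm. Math. Phys. 343 (2016), 83--127.

\bibitem[GS]{GS} C.~Gordon and D.~Schueth, \emph{Isospectral potentials and conformally equivalent isospectral metrics on spheres, balls and Lie groups}, J. Geom. Anal. 13 (2003), 300--328.

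\bibitem[GW]{GW} C.~Gordon and E.~Wilson, \emph{Isospectral deformations of compact solvmanifolds}, J. Differential Geom. 19 (1984), 241--256.

\bibitem[JS]{JS} D.~Jakobson and A.~Strohmaier, \emph{High energy limits of Laplace-type and Dirac-type eigenfunctions and frame flows}, Comm. Math. Phys. 270 (2007), 813--833.

\bibitem[Ku]{Ku} R.~Kuwabara, \emph{Isospectral connections on line bundles}, Math. Z. 204 (1990), 465--473.

\bibitem[La]{La} P.~Lax, \emph{Integrals of nonlinear equations of evolution and solitary waves}, Comm. Pure Appl. Math. 21 (1968), 467--490.

\bibitem[P1]{P1} G.~Paternain, \emph{Transparent connections over negatively curved surfaces}, J. Mod. Dyn. 3 (2009), 311--333.

\bibitem[P2]{P2} G.~Paternain, \emph{B\"acklund transformations for transparent connections}, J. Reine Angew. Math. 658 (2011), 27--37.

\bibitem[SS]{SS} J.~Simons and D.~Sullivan, \emph{Structured vector bundles define differential K-theory}, in Quanta of Maths, Clay Math. Proc. 11 (2010), 579--599.

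\bibitem[TWZ]{TWZ} T.~Tradler, S.~O.~Wilson and M.~Zeinalian, \emph{Loop differential K-theory}, arXiv:1201.4593.

\end{thebibliography}

\end{document}
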